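\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator{\re}{Re}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}

\title{\bf \Large Entire Functions and Basin Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the boundary of an immediate attracting basin of a transcendental entire function of finite order has Hausdorff dimension strictly greater than one, and that its harmonic measure is singular with respect to length. No assumption is made on the singular values, on the degree of the map on the basin, or on the boundedness of the basin. For functions of finite order, this answers a question from Hayman's list of problems. The proofs work whenever
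$$
\int^\infty \frac{\log\log M(r,f)}{r^{3/2}}\, dr < \infty .
$$
They carry an idea of Ivrii and Urba\'nski from inner functions to the dynamical plane: the total distortion of the map over the basin is finite, and therefore iteration along most orbits is nearly linear, on disks large enough to cross the Julia set.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a transcendental entire function with an attracting or superattracting periodic point $a$ of period $p$. The {\em immediate basin} $U$ of $a$ is the component of the Fatou set that contains $a$. It is simply connected by a theorem of Baker \cite{baker}, but it may be unbounded, and $f^p : U \to U$ may have infinite degree. Here and below, $f^n$ is the $n$-th iterate and boundaries are taken in $\C$.

For rational maps, the boundary of a simply connected attracting basin is either analytic or fractal. In the second case, harmonic measure is singular with respect to length and the dimension of the boundary exceeds one. This is the work of Przytycki, Urba\'nski and Zdunik \cite{PUZ, zdunik90, zdunik91, przytycki}. Whether basin boundaries of transcendental entire functions have dimension greater than one is a question from Hayman's list \cite{HL}; see \cite{BKMPZ} for a discussion. Some care is called for, since an entire transcendental Julia set can have dimension one \cite{bishop}.

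Write $M(r,f) = \max_{|z|=r} |f(z)|$. We will assume that
\begin{equation}
\label{eq:growth}
\int^\infty \frac{\log\log M(r,f)}{r^{3/2}}\, dr < \infty .
\end{equation}
This holds for every function of finite order, and more generally when $M(r,f) \le \exp\exp(r^\alpha)$ for some $\alpha < 1/2$ and all large $r$.

\begin{theorem}
\label{thm:dimension}
Let $f$ be a transcendental entire function satisfying \eqref{eq:growth}, and let $U$ be the immediate basin of an attracting periodic point. Then $\partial U$ contains a compact set $\Lambda$, invariant and uniformly expanding under an iterate of $f$, with
$$
\dim_{\mathrm H} \Lambda > 1 .
$$
In particular, $\dim_{\mathrm H} \partial U > 1$.
\end{theorem}

The other half of the rational picture also survives.

\begin{theorem}
\label{thm:singular}
Under the same hypotheses, the harmonic measure of $U$ is carried by a set of zero length.
\end{theorem}

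If $\varphi : \D \to U$ is a Riemann map with $\varphi(0) = a$, then $F = \varphi^{-1} \circ f^p \circ \varphi$ is an inner function fixing the origin. Let $m$ be normalized Lebesgue measure on the unit circle. On the way to the two theorems above, we prove:

\begin{theorem}
\label{thm:entropy}
Under the same hypotheses, $F$ has a finite angular derivative almost everywhere and
$$
\int_{\partial \D} \log |F'| \, dm < \infty .
$$
\end{theorem}

\begin{remark}
(i) The closest earlier work is by Bara\'nski, Karpi\'nska, Mart\'i-Pete, Pardo-Sim\'on and Zdunik \cite{BKMPZ}, following \cite{BKZ} for the exponential family. They prove that the hyperbolic dimension of $\partial U$ exceeds one in two situations. In the first, $U$ is bounded. In the second, $f$ belongs to the Eremenko--Lyubich class $\mathcal B$, the degree of $f^p$ on $U$ is infinite, and the singular values of $f^p|_U$ are compactly contained in $U$. Theorem \ref{thm:dimension} needs none of these conditions. On the other hand, \cite{BKMPZ} allows arbitrary growth and treats some parabolic basins. We prove nothing about parabolic basins, or about unbounded basins of functions that violate \eqref{eq:growth}.

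(ii) Jov\'e \cite{jove} constructs inverse branches at typical boundary points by Pesin theory. She assumes that $\log|f'|$ is integrable for harmonic measure with positive integral, and that the singular values are thin near $\partial U$. Our inverse branches come from a different source and need neither assumption.

(iii) The integral in Theorem \ref{thm:entropy} is the entropy of $F$ \cite{craizer}. Its finiteness is the hypothesis of the orbit counting theorem \cite[Theorem 1.1]{IU}, which therefore applies to all the basins considered here.
\end{remark}

\subsection{An outline of the argument}

Ivrii and Urba\'nski \cite{IU} showed that an inner function of finite entropy is asymptotically linear along almost every inverse orbit, however its critical values are placed. They integrate a local measure of distortion against $\log\frac{1}{|z|}\, dA_{\hyp}$ and find that the total is finite. Since the pre-images of a fundamental domain are disjoint, this one integral controls the distortion accumulated along whole orbits.

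We apply this scheme to $f$ itself. The distortion of $f$ at $w \in U$ compares the distance from $w$ to $\partial U$ with the size of the disk about $w$ on which $f$ is close to affine. Condition \eqref{eq:growth} makes the total distortion finite, and this is its only role. It follows that for most points $w$ near $\partial U$, an iterate of $f$ enlarges a neighbourhood of $w$ that crosses $\partial U$ to a definite size, almost linearly.

Since $\partial U$ is not flat at unit scale, it is then not flat at most small scales. This forces $\log|\varphi'|$ to have fluctuations of size $\sqrt t$ on the circle $|z| = 1 - e^{-t}$. The inverse branches that land where $|\varphi'|$ is large form an iterated function system of dimension greater than one. The use of such fluctuations to raise the dimension is due to Zdunik \cite{zdunik90, zdunik91}, and the estimates on Bloch functions go back to Makarov \cite{makarov}. The passage from non-flatness at many scales to a dimension bound is in the spirit of Bishop and Jones \cite{BJ}.

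\section{Riemann maps and inner functions}
\label{sec:background}

Let $\varphi$ map $\D$ conformally onto a domain $U \subset \C$, and write $d(w) = d_U(w) = \dist(w, \partial U)$. By Koebe's theorem,
\begin{equation}
\label{eq:koebe}
\tfrac14 (1-|z|)\,|\varphi'(z)| \, \le \, d(\varphi(z)) \, \le \, 2 (1-|z|)\, |\varphi'(z)| .
\end{equation}
If $f$ maps $U$ holomorphically into another simply connected domain $\widetilde U \ne \C$, the theorems of Schwarz and Koebe give
\begin{equation}
\label{eq:schwarz}
|f'(w)| \, d_U(w) \le 4\, d_{\widetilde U}(f(w)).
\end{equation}
We will also need the following classical weak-type estimate.

\begin{lemma}
\label{lem:weak}
If $\psi$ is univalent in $\D$, then for all $0<r<1$ and $\lambda > 0$,
$$
m \{ \zeta : |\psi(r\zeta) - \psi(0)| > \lambda \} \le C \, (|\psi'(0)|/\lambda)^{1/2},
$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Normalize $\psi(0) = 0$, $\psi'(0) = 1$, and let $R \ge 1$. If $|\psi(z)| = R$, the growth theorem gives $R \le |z|/(1-|z|)^2$, so $\log \frac{1}{|z|} \le 3R^{-1/2}$. By Jensen's formula,
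$\int \log|\psi(r\zeta) - b| \, dm \le \log R + 3R^{-1/2}$ whenever $|b| = R$. Averaging over $b$, we get $\int \log^+ (|\psi(r\zeta)|/R) \, dm \le 3R^{-1/2}$. Hence $m\{|\psi(r\zeta)| > eR\} \le 3R^{-1/2}$.
\end{proof}

Suppose now that $U$ and $\widetilde U$ are simply connected Fatou components of an entire function $f$, with $f(U) \subset \widetilde U$. The complete invariance of the Fatou set has two consequences that we use repeatedly:
\begin{itemize}
\item $f(\partial U) \subset \partial \widetilde U$;
\item a connected subset of $f^{-1}(\widetilde U)$ that meets $U$ is contained in $U$.
\end{itemize}
Choose Riemann maps with $\widetilde\varphi(0) = f(\varphi(0))$. Since $\varphi$ has radial limits in $\partial U$ almost everywhere, the first property shows that $F = \widetilde\varphi^{-1} \circ f \circ \varphi$ is inner. It satisfies $F(0) = 0$. We denote its hyperbolic derivative by
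$$
\|F'(z)\| = \frac{(1-|z|^2)|F'(z)|}{1-|F(z)|^2} \le 1 .
$$

The {\em depth} of $z = r\zeta \in \D$ is $t(z) = \log \frac{1}{1-r}$. We work with the measure
$$
d\nu = \frac{1}{2\pi} \log\frac{1}{|z|} \cdot \frac{4\, dA(z)}{(1-|z|^2)^2}.
$$
In the coordinates $(t,\zeta)$, we have $d\nu \le 4\, dt\, dm$ everywhere, and
$$
d\nu \, \asymp \, dt\, dm \, \asymp \, \frac{dA(z)}{1-|z|}, \qquad |z| \ge 1/2 .
$$
The next lemma is the identity behind the monotonicity of area in \cite{IU}.

\begin{lemma}
\label{lem:change}
If $F$ is inner, $F(0) = 0$, and $u \ge 0$ is measurable, then
$$
\int_\D (u \circ F) \, \|F'\|^2 \, d\nu = \int_\D u \, d\nu .
$$
\end{lemma}

\begin{proof}
By Frostman's theorem, $\sum_{F(w) = z} \log\frac{1}{|w|} = \log\frac{1}{|z|}$ for almost every $z$. Now change variables.
\end{proof}

Finally, if $|F'(0)| < 1$, the Schwarz lemma for $F(z)/z$ gives
\begin{equation}
\label{eq:kappa}
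1 - |F(z)| \ge \kappa\, (1-|z|) \quad \text{for } |z| \ge \tfrac12, \qquad \kappa = \frac{3}{2+|F'(0)|} > 1 .
\end{equation}

\part{Linear Structure in the Dynamical Plane}

In Section \ref{sec:distortion}, we define the distortion of an entire function on a Fatou component. In Section \ref{sec:total}, we bound its integral and prove Theorem \ref{thm:entropy}. In Section \ref{sec:linear}, we deduce that most orbits are nearly linear until they reach a fixed compact subset of the basin.

\section{Distortion of an Entire Function}
\label{sec:distortion}

Let $\rho_f(w)$ be the largest radius $s$ such that $f' \neq 0$ and $|f''/f'| \le 1/s$ on the disk $B(w,s)$. At critical points, set $\rho_f = 0$. The function $\rho_f$ is continuous, and
\begin{equation}
\label{eq:local}
\biggl| \log \frac{f'(u)}{f'(w)} \biggr| \le \frac{|u-w|}{\rho_f(w)}, \qquad u \in B(w, \rho_f(w)).
\end{equation}
For a Riemann map $\varphi : \D \to U$, we define the {\em distortion} of $f$ at $z \in \D$ by
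$$
\delta_f(z) = \min \Biggl \{ 1, \, \sqrt{\frac{d_U(w)}{\rho_f(w)}} \Biggr \}, \qquad w = \varphi(z).
$$

We will often use an elementary fact. If $|h'/h'(w) - 1| \le 1/4$ on $B(w,s)$, then $h$ is univalent there and
\begin{equation}
\label{eq:affine}
B \bigl( h(w), \tfrac34 s |h'(w)| \bigr) \subset h(B(w,s)) \subset B \bigl( h(w), \tfrac54 s|h'(w)| \bigr).
\end{equation}

The distortion of $f$ dominates the M\"obius distortion of its inner function.

\begin{lemma}
\label{lem:mobius}
Let $f : U \to \widetilde U$ and $F$ be as in Section \ref{sec:background}. Then
$$
1 - \|F'\|^2 \le 14\, \delta_f .
$$
\end{lemma}

\begin{proof}
Fix $z$, and abbreviate $w = \varphi(z)$, $\delta = \delta_f(z)$, $\rho = \rho_f(w)$, $d = d_U(w)$ and $\widetilde d = d_{\widetilde U}(f(w))$. We may assume that $\delta < 1/7$. By \eqref{eq:local}, we have $|f'/f'(w) - 1| \le 1/4$ on $B(w,\rho/5)$. This disk contains a point of $\partial U$ nearest to $w$, whose image lies in $\partial \widetilde U$. Hence $\widetilde d \le \frac54 d\, |f'(w)|$. By \eqref{eq:affine}, the branch $\Phi$ of $f^{-1}$ with $\Phi(f(w)) = w$ is defined on
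$$
B = B \bigl( f(w), \, \widetilde d / (10\, \delta^2) \bigr).
$$

Let $\psi : \D \to \widetilde U$ be a Riemann map with $\psi(0) = f(w)$. By Koebe's theorems, $|\psi(y) - \psi(0)| \le 4 \widetilde d/(1-|y|)^2$. Thus $\psi(y) \in B$ for $|y| < s := 1 - 7\delta$. The connected set $\Phi(\psi(s\D))$ lies in $f^{-1}(\widetilde U)$ and contains $w$, so it lies in $U$. Consequently, $G(y) = \varphi^{-1}(\Phi(\psi(sy)))$ is a self-map of $\D$ with $G(0) = z$. The composition $F \circ G$ is $y \mapsto sy$ followed by an automorphism of $\D$. The Schwarz lemma for $G$ now gives $\|F'(z)\| \ge s$.
\end{proof}

\begin{lemma}
\label{lem:composition}
Let $f_1 : U \to \widetilde U$ have inner function $F_1$, and let $f_2$ be entire and non-constant. If $\delta_{f_2}$ is computed on $\widetilde U$, then
$$
\delta_{f_2 \circ f_1} \le 4\, (\delta_{f_1} + \delta_{f_2} \circ F_1).
$$
\end{lemma}

\begin{proof}
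Put $\rho_1 = \rho_{f_1}(w)$ and $\rho_2 = \rho_{f_2}(f_1(w))$. We may assume that both are positive. Let
$$
s = \min \biggl\{ \frac{\rho_1}{2}, \, \frac{\rho_2}{4|f_1'(w)|} \biggr\}.
$$
On $B(w,s)$, we have $|f_1'| \le 2|f_1'(w)|$, so $f_1$ maps this disk into $B(f_1(w), \rho_2)$. There,
$$
\biggl| \frac{(f_2 \circ f_1)''}{(f_2 \circ f_1)'} \biggr| \le \frac{1}{\rho_1} + \frac{2|f_1'(w)|}{\rho_2} \le \frac1s .
$$
Hence $\rho_{f_2 \circ f_1}(w) \ge s$. By \eqref{eq:schwarz}, $d_U(w)/s$ is at most the larger of $2 d_U(w)/\rho_1$ and $16\, d_{\widetilde U}(f_1(w))/\rho_2$. Take square roots.
\end{proof}

\section{Total Distortion}
\label{sec:total}

The following theorem takes the place of the bound on total linear distortion in \cite{IU}. It involves no dynamics.

\begin{theorem}
\label{thm:total}
Suppose $f$ is a transcendental entire function satisfying \eqref{eq:growth}. For any conformal map $\varphi : \D \to U \subset \C$,
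$$
\int_\D \delta_f \, d\nu < \infty .
$$
\end{theorem}

\begin{proof}
Implicit constants depend only on $f$ and $\varphi$.

\medskip

{\em Step 1.} For a suitable constant $C$ and all large $R$, the function $T(R) = R + C \log M(5R,f)$ has the following two properties:
\begin{enumerate}
\item[(a)] $f$ has at most $T(R)$ critical points in $B(0,2R)$.
\item[(b)] If $|u| \le R+1$, $0 < s \le 1$, and $u$ is at distance at least $s$ from every critical point, then $|f''(u)/f'(u)| \le T(R)/s$.
\end{enumerate}
Indeed, Jensen's formula and Cauchy's estimate show that the number of critical points in $B(0,2R)$ and the integral $\int \bigl| \log|f'(2R\zeta)| \bigr| \, dm$ are both $O(\log M(5R,f))$. This gives (a). It also gives (b), because the differentiated Poisson--Jensen formula yields
$$
\biggl| \frac{f''(u)}{f'(u)} \biggr| \le \frac{4R}{(2R-|u|)^2} \int \bigl| \log|f'(2R\zeta)| \bigr| \, dm + \sum_{c} \biggl( \frac{1}{|u-c|} + \frac{1}{2R-|u|} \biggr),
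$$
where $c$ runs over the critical points in $B(0,2R)$, with multiplicity.

For large integers $k$, define $R_k$ by $T(R_k) = e^{k/20}$. At most $20 \log T(R)$ of the $R_k$ lie below $R$. Therefore \eqref{eq:growth} implies that
\begin{equation}
\label{eq:Rk}
\sum_k R_k^{-1/2} \, \lesssim \, \int^\infty \frac{\log T(R)}{R^{3/2}} \, dR \, < \, \infty .
\end{equation}

{\em Step 2.} Let $S_k = \{ k \le t(z) < k+1 \}$ and $s_k = e^{-k/8}$. We remove three sets from $S_k$.

The first is the set $X_1$ where $|\varphi| > R_k$. By Lemma \ref{lem:weak}, $\nu(X_1) \lesssim R_k^{-1/2}$.

The second is the set $X_2$ where $|\varphi| \le R_k$ and $d \circ \varphi > e^{-k/4}$. On it, $|\varphi'| \gtrsim e^{3k/4}$ by \eqref{eq:koebe}, while $dA \asymp e^{-k} d\nu$. Since $\varphi(X_2)$ has area at most $\pi R_k^2$,
$$
\nu(X_2) \lesssim R_k^2\, e^{-k/2} \le e^{-2k/5}.
$$

The third is the set $X_3$ of the remaining points $z$ for which $\varphi(z)$ is within $2s_k$ of a critical point. Such a point $\varphi(z)$ is also within $s_k$ of $\partial U$. By (a), $\varphi(X_3)$ is covered by $T(R_k)$ disks $B(b, 5s_k)$ with $b \in \partial U$. The univalent functions $\psi = 1/(\varphi - b)$ have $|\psi(0)|$ and $|\psi'(0)|$ bounded uniformly in $b \in \partial U$. Applying Lemma \ref{lem:weak} to them, we get
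$$
\nu(X_3) \lesssim T(R_k) \, s_k^{1/2} = e^{-k/80}.
$$

{\em Step 3.} At every other point $z \in S_k$, property (b) shows that $\rho_f(\varphi(z)) \ge s_k/T(R_k)$. Hence
$$
\delta_f(z)^2 \le e^{-k/4}\, T(R_k)/s_k = e^{-3k/40}.
$$
Since $\delta_f \le 1$ and $\nu(S_k) \le 4$, we obtain $\int_{S_k} \delta_f \, d\nu \lesssim R_k^{-1/2} + e^{-k/80}$. This is summable by \eqref{eq:Rk}.
\end{proof}

Condition \eqref{eq:growth} does not pass to iterates, but the finiteness of the total distortion does.

\begin{corollary}
\label{cor:iterate}
If $f$ satisfies \eqref{eq:growth} and $U$ is the immediate basin of an attracting point of period $p$, then $\int_\D \delta_{f^p} \, d\nu < \infty$ on $U$.
\end{corollary}

\begin{proof}
Let $U_j$ be the component of the cycle that contains $f^j(U)$, and let $F_j$ be the inner function of $f^j : U \to U_j$. Suppose that $\delta_{f^j}$ is integrable. Compute $\delta_f$ on $U_j$. As $\delta_f \le 1$, Lemmas \ref{lem:change} and \ref{lem:mobius} give
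$$
\int \delta_f \circ F_j \, d\nu \, \le \, \int (1 - \|F_j'\|^2) \, d\nu + \int \delta_f \, d\nu \, \le \, 14 \int \delta_{f^j} \, d\nu + \int \delta_f \, d\nu .
$$
The right side is finite by Theorem \ref{thm:total}. By Lemma \ref{lem:composition}, $\delta_{f^{j+1}}$ is integrable, and we conclude by induction.
\end{proof}

From now on, we replace $f$ by $f^p$ and write $\delta = \delta_f$. The growth condition will not be used again. Our standing assumption is:
\begin{quote}
$f$ is a transcendental entire function, $U$ is the immediate basin of an attracting fixed point $\varphi(0)$, and $\int_\D \delta \, d\nu < \infty$.
\end{quote}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
We use the relation between entropy and M\"obius distortion from \cite{ivrii, IU}. The function
$$
Q(z) = \log \frac{1-|F(z)|^2}{1-|z|^2}
$$
is non-negative, vanishes at $0$, and has Laplacian $4(1-\|F'\|^2)/(1-|z|^2)^2$. By Green's formula and Lemma \ref{lem:mobius},
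$$
\int Q(r\zeta) \, dm \, \le \, \int_\D (1-\|F'\|^2) \, d\nu \, \le \, 14 \int_\D \delta \, d\nu .
$$
By the Julia--Carath\'eodory theorem, $Q(r\zeta) \to \log|F'(\zeta)|$ as $r \to 1$, where $|F'(\zeta)| = \infty$ if there is no finite angular derivative. Fatou's lemma completes the proof.
\end{proof}

\begin{remark}
If $U$ is bounded, one can keep $R_k$ constant in the proof of Theorem \ref{thm:total}, and $X_1$ is empty. The standing assumption then holds without \eqref{eq:growth}.
\end{remark}

\section{Most Orbits Are Linear}
\label{sec:linear}

Fix $r_0 \in [1/2, 1)$. For $|z| > r_0$, let $n(z)$ be the first time $n$ at which $|F^n(z)| \le r_0$. By \eqref{eq:kappa},
\begin{equation}
\label{eq:time}
n(z) \le 1 + t(z)/\log \kappa .
\end{equation}
Define the {\em cumulative distortion}
$$
\widehat\delta(z) = \sum_{j=0}^{n(z)-1} \delta(F^j(z)).
$$
We call $z$ {\em $r_0$-good} if $\widehat\delta(z) \le 1/200$, and {\em $r_0$-bad} otherwise.

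\begin{lemma}
\label{lem:good}
Suppose $z$ is $r_0$-good, and put $w = \varphi(z)$, $n = n(z)$. Then
\begin{equation}
\label{eq:good1}
\biggl| \frac{(f^n)'(u)}{(f^n)'(w)} - 1 \biggr| \le \frac14, \qquad u \in B(w, 8d(w)),
\end{equation}
and
\begin{equation}
\label{eq:good2}
\tfrac45\, d(f^n(w)) \, \le \, |(f^n)'(w)| \, d(w) \, \le \, 4\, d(f^n(w)).
\end{equation}
In particular, $f^n$ maps $B(w,8d(w))$ univalently onto a domain that contains $B\bigl(f^n(w), 4d(f^n(w))\bigr)$.
\end{lemma}

\begin{proof}
Write $w_j = f^j(w)$ and $\delta_j = \delta(F^j(z))$. Suppose that \eqref{eq:good1} holds for the iterates $f^0, \dots, f^k$, where $k < n$. For $u \in B(w, 8d(w))$ and $j \le k$, inequality \eqref{eq:schwarz} gives
$$
|f^j(u) - w_j| \, \le \, 10\, |(f^j)'(w)|\, d(w) \, \le \, 40\, d(w_j) \, = \, 40\, \delta_j^2 \, \rho_f(w_j).
$$
By \eqref{eq:local} and the chain rule,
$$
\biggl| \log \frac{(f^{k+1})'(u)}{(f^{k+1})'(w)} \biggr| \le 40 \sum_{j \le k} \delta_j^2 \le \frac15 .
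$$
As $e^{1/5} - 1 < 1/4$, this proves \eqref{eq:good1} by induction.

The upper bound in \eqref{eq:good2} is \eqref{eq:schwarz}. For the lower bound, apply $f^n$ to a point of $\partial U$ nearest to $w$, and recall that its image is in $\partial U$. The last assertion follows from \eqref{eq:affine}.
\end{proof}

The next theorem is a finite-time counterpart, in the dynamical plane, of the linear structure theorem of \cite{IU}.

\begin{theorem}[Linear structure]
\label{thm:linear}
For every $\varepsilon > 0$, there is an $r_0 \in [1/2,1)$ such that for all $L \ge 1$, the $r_0$-bad points of depth at most $L$ have $dt\, dm$ measure at most $\varepsilon L$.
\end{theorem}

\begin{proof}
Let $A_k = \{ z : n(z) = k+1 \}$ for $k \ge 0$. These sets partition the annulus $\{ r_0 < |z| < 1 \}$, and $A_k = F^{-j}(A_{k-j})$ for $0 \le j \le k$. Write $P_j = \|(F^j)'\|^2$. By the chain rule, $P_j$ decreases with $j$ and
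$$
1 - P_k = \sum_{j=0}^{k-1} P_j \cdot (1-\|F'\|^2) \circ F^j \, \le \, 14 \sum_{j=0}^{k-1} P_j \cdot \delta \circ F^j .
$$
Hence, on $A_k$,
$$
\min(1, \widehat\delta) \, \le \, (1 - P_k) + P_k\, \widehat\delta \, \le \, 15 \sum_{j=0}^{k} P_j \cdot \delta \circ F^j .
$$
We integrate over $A_k$ and apply Lemma \ref{lem:change} to each inner function $F^j$:
$$
\int_{A_k} \min(1, \widehat\delta) \, d\nu \, \le \, 15 \sum_{j=0}^k \int_{A_{k-j}} \delta \, d\nu \, \le \, 15 \int_{|z| > r_0} \delta \, d\nu .
$$
Thus the bad points of $A_k$ have $\nu$ measure at most $3000 \int_{|z|>r_0} \delta \, d\nu$. This bound is independent of $k$ and tends to $0$ as $r_0 \to 1$. By \eqref{eq:time}, at most $1 + L/\log\kappa$ of the sets $A_k$ contain points of depth at most $L$.
\end{proof}

\part{Geometry of the Boundary}

In Section \ref{sec:nonlinear}, we show that the Riemann map is far from linear near every good point of large depth. This proves Theorem \ref{thm:singular} and produces the fluctuations of $\log|\varphi'|$. In Section \ref{sec:links}, we find inverse branches that lead from typical boundary points back to a prescribed disk. In Section \ref{sec:repeller}, we combine the two to prove Theorem \ref{thm:dimension}.

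\section{Nonlinearity of the Riemann Map}
\label{sec:nonlinear}

Let
$$
N_\varphi(z) = (1-|z|)\, |\varphi''(z)/\varphi'(z)| .
$$
We use the fact, proved in Appendix \ref{sec:continuation}, that $\varphi$ does not extend holomorphically across any arc of the unit circle.

\begin{lemma}
\label{lem:notflat}
For every $r_0 \in [1/2,1)$, there are $R, \eta, t_0 > 0$ with the following property. If $z$ is $r_0$-good and $t(z) \ge t_0$, then $N_\varphi \ge \eta$ at some point of the hyperbolic ball $B_{\hyp}(z,R)$.
\end{lemma}

\begin{proof}
Otherwise, there are good points $z_j$ with $|z_j| \to 1$ such that $N_\varphi < 1/j$ on $B_{\hyp}(z_j, j)$. Put
$$
y_j = (1-|z_j|) \frac{z_j}{|z_j|}, \qquad w_j = \varphi(z_j), \qquad a_j = y_j\, \varphi'(z_j),
$$
and rescale:
$$
\varphi_j(u) = \frac{\varphi(z_j + y_j u) - w_j}{a_j}.
$$
The domain $\Omega_j$ of $\varphi_j$ is a disk, and these disks exhaust the half-plane $\Pi = \{ \re u < 1 \}$. The image of $\varphi_j$ is $U_j = (U - w_j)/a_j$. By assumption, $\varphi_j''/\varphi_j' \to 0$, so $\varphi_j$ converges to the identity locally uniformly in $\Pi$. Hence each compact subset of $\Pi$ lies in $U_j$ for large $j$. Koebe's theorem gives
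$$
\dist(\varphi_j(u), \partial U_j) \le 4\, |\varphi_j'(u)| \dist(u, \partial\Omega_j).
$$
Applying this to points $u \in \Pi$ close to $\partial \Pi$, we see that every point of $\partial\Pi$ is a limit of points of $\partial U_j$.

By \eqref{eq:koebe}, $|a_j|/4 \le d(w_j) \le 2|a_j|$. Lemma \ref{lem:good} therefore applies to the maps
$$
\Theta_j(u) = f^{n(z_j)}(w_j + a_j u), \qquad |u| < 2 .
$$
The points $\Theta_j(0)$ lie in the compact set $\varphi(\{|z| \le r_0\})$. The derivatives $|\Theta_j'|$ are bounded above and below by \eqref{eq:good1} and \eqref{eq:good2}. A subsequence thus converges to a univalent map $\Theta$ on $B(0,2)$.

Since $f(U) \subset U$, Hurwitz's theorem shows that $\Theta(\Pi \cap B(0,2)) \subset U$. Since $f(\partial U) \subset \partial U$, the map $\Theta$ takes the chord $I = \partial\Pi \cap B(0,2)$ into $\partial U$. Hence $\Psi = \varphi^{-1} \circ \Theta$ is holomorphic in $\Pi \cap B(0,2)$, and $|\Psi(u)| \to 1$ as $u \to I$. By reflection, $\Psi$ extends across $I$. Near a point of $I$ where $\Psi' \ne 0$, the map $\Theta \circ \Psi^{-1}$ continues $\varphi$ across an arc of the unit circle. This contradicts Theorem \ref{thm:continuation}.
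\end{proof}

\subsection{Singularity of harmonic measure}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Let $E \subset \partial\D$ be the set where $\varphi'$ has a finite non-tangential limit. By a theorem of Makarov and Pommerenke \cite[Chapter VI]{GM}, if $m(E) = 0$, then harmonic measure is carried by a set of zero length.

Suppose that $m(E) > 0$. Choose $r_0$ from Theorem \ref{thm:linear} with $\varepsilon = m(E)/2$, and let $R, \eta$ be given by Lemma \ref{lem:notflat}. By Privalov's theorem, the limit of $\varphi'$ is non-zero at almost every $\zeta \in E$. At such a point, Cauchy's estimate shows that $N_\varphi \to 0$ in every Stolz angle. By Lemma \ref{lem:notflat}, $r\zeta$ is then bad for all $r$ close to $1$. Consequently, the bad points of depth at most $L$ have $dt\,dm$ measure at least $(m(E) - o(1))L$ as $L \to \infty$. This contradicts the choice of $r_0$.
\end{proof}

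\subsection{Fluctuations of the derivative}

\begin{theorem}
\label{thm:fluctuations}
There are $c_1, c_2 > 0$ such that for all sufficiently large $t$,
$$
m \bigl\{ \zeta : \log |\varphi'(r\zeta)| \ge c_1 \sqrt t \bigr\} \ge c_2, \qquad r = 1 - e^{-t}.
$$
\end{theorem}

\begin{proof}
Let $b = \log(\varphi'/\varphi'(0))$, with $b(0) = 0$.

\medskip

{\em Step 1.} We first show that
\begin{equation}
\label{eq:variance}
\int |b(r\zeta)|^2 \, dm \gtrsim t .
\end{equation}
Choose $r_0$ from Theorem \ref{thm:linear} with $\varepsilon = 1/2$, and take $R, \eta, t_0$ from Lemma \ref{lem:notflat}. Let $\mathcal G$ be the set of good points with depth between $t_0$ and $t - R - 2$. For large $t$, we have $\nu(\mathcal G) \gtrsim t$. By Lemma \ref{lem:notflat} and the sub-mean value inequality,
$$
\int_{B_{\hyp}(z,R+1)} |b'|^2 \, dA \gtrsim \eta^2, \qquad z \in \mathcal G .
$$
We integrate this over $\mathcal G$ against $\nu$. Depth is $1$-Lipschitz in the hyperbolic metric, and $\nu(B_{\hyp}(u,R+1)) \lesssim 1-|u|$. Hence Fubini's theorem gives
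$$
\int_{t(u) \le t-1} |b'(u)|^2 (1-|u|) \, dA(u) \gtrsim t .
$$
On the domain of integration, $\log(r/|u|) \gtrsim 1-|u|$. Now \eqref{eq:variance} follows from the Littlewood--Paley identity
$$
\int |b(r\zeta)|^2 \, dm = \frac{2}{\pi} \int_{|u|<r} |b'(u)|^2 \log\frac{r}{|u|} \, dA(u).
$$

{\em Step 2.} Since $\varphi$ is univalent, $(1-|z|^2)|b'(z)| \le 6$. Makarov's moment inequality \cite[Theorem 8.9]{pommerenke} therefore gives $\int |b(r\zeta)|^4 \, dm \lesssim t^2$. Put $v(\zeta) = \re b(r\zeta)$. As $b$ and $b^2$ have mean zero,
$$
\int v \, dm = 0, \qquad \int v^2 \, dm \asymp t, \qquad \int v^4 \, dm \lesssim t^2 .
$$
H\"older's inequality $\int v^2 \le (\int |v|)^{2/3} (\int v^4)^{1/3}$ shows that
$$
\int v^+ \, dm = \frac12 \int |v| \, dm \ge 2c\sqrt t
$$
for some $c > 0$. By the Cauchy--Schwarz inequality,
$$
c\sqrt t \, \le \, \int_{v \ge c\sqrt t} v \, dm \, \lesssim \, \sqrt t \cdot m\{ v \ge c \sqrt t \}^{1/2}.
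$$
Since $\log|\varphi'(r\zeta)| = v(\zeta) + \log|\varphi'(0)|$, the theorem holds with $c_1 = c/2$.
\end{proof}

\section{Linking Branches}
\label{sec:links}

An inverse branch of $f^n$ can take points of $\partial U$ to the boundary of another Fatou component. To prevent this, we keep track of how $U$ enters each disk.

A {\em chart} is a pair $(B,V)$, where $B$ is an open disk that meets $\partial U$ and $V$ is a component of $U \cap B$. Let $E(B,V)$ be the set of $\zeta \in \partial\D$ such that $\varphi(r\zeta)$ converges to a point of $B$ and lies in $V$ for all $r$ close to $1$.

\begin{lemma}
\label{lem:access}
Let $(B,V)$ be a chart.

{\em (i)} Suppose $\gamma$ is a curve in $\D$ that ends at $\zeta \in \partial\D$. If $\varphi \circ \gamma$ eventually lies in $V$ and converges to a point of $B$, then $\zeta \in E(B,V)$.

{\em (ii)} The set $E(B,V)$ has positive measure.
\end{lemma}

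\begin{proof}
(i) By Wolff's length-area lemma \cite[Section 2.2]{pommerenke}, there are circular crosscuts around $\zeta$, with radii tending to $0$, whose images have spherical length tending to $0$. By Lindel\"of's theorem for conformal maps \cite[Corollary 2.17]{pommerenke}, $\varphi$ has the same limit along the radius to $\zeta$ as along $\gamma$. Each small crosscut joins $\gamma$ to the radius, and its image lies in $U \cap B$. Hence the tails of the two image curves lie in the same component of $U \cap B$.

(ii) Since $V \ne B$, there is a point $x \in \partial V \cap B$, and necessarily $x \in \partial U$. Take $w \in V$ close to $x$, and choose an automorphism $\tau$ of $\D$ so that $\psi = \varphi \circ \tau$ satisfies $\psi(0) = w$. Then $|\psi'(0)| \le 4d(w)$. By Lemma \ref{lem:weak}, the $H^{1/3}$ norm of $\psi - w$ is $O(d(w))$. By the Hardy--Littlewood maximal theorem, there is a set of $\zeta$ of positive measure on which the radial limit of $\psi$ exists and $\sup_r |\psi(r\zeta) - w| \le C d(w)$, with $C$ absolute. If $w$ is close enough to $x$, these curves stay in $V$ and end in $B$. By (i), $\tau(\zeta) \in E(B,V)$.
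\end{proof}

A {\em link} from a chart $(B',V')$ to a chart $(B,V)$ is an inverse branch $H$ of an iterate of $f$, defined on a disk containing $\overline{B'}$, such that
$$
H(\overline{B'}) \subset B, \qquad H(V') \subset V .
$$

\begin{lemma}
\label{lem:links}
Let $(B,V)$ be a chart and $\varepsilon > 0$. There exist finitely many charts $(B',V')$, each with a link to $(B,V)$, numbers $\sigma > 0$ and $r_1 < 1$, and a set $Y \subset \partial\D$ with $m(Y) < \varepsilon$, with the following property. For each $\zeta \notin Y$, one of these charts satisfies
$$
\varphi(r\zeta) \in V' \quad \text{and} \quad B(\varphi(r\zeta), \sigma) \subset B', \qquad r_1 < r < 1 .
$$
\end{lemma}

\begin{proof}
Consider the countably many charts $(B',V')$ for which $B'$ has rational center and radius and which admit a link to $(B,V)$. Let $Z$ be the union of the corresponding sets $E(B',V')$. It suffices to show that $m(Z) = 1$: we can then keep finitely many charts and make $\sigma$ and $r_1$ uniform outside a set of small measure.

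Fix $q \ge 0$. Harmonic measure has no atoms, so for almost every $\zeta \in E(B,V)$ the radial limit $y = \varphi(\zeta)$ is not a critical point of $f^q$. Also, for almost every $\zeta$, the curve $r \mapsto F^q(r\zeta)$ ends at the point $F^q(\zeta) \in \partial\D$. Let $H$ be the local inverse of $f^q$ that takes $f^q(y)$ to $y$. Choose a small rational disk $B' \ni f^q(y)$ such that $H$ is defined on a larger disk and $H(\overline{B'}) \subset B$.

The curve $\varphi(F^q(r\zeta)) = f^q(\varphi(r\zeta))$ eventually lies in a component $V'$ of $U \cap B'$. The set $H(V')$ is a connected subset of $f^{-q}(U) \cap B$ that meets $V$, so it is contained in $V$. Thus $H$ is a link. By Lemma \ref{lem:access}(i), $F^q(\zeta) \in E(B',V') \subset Z$.

We have shown that almost every point of $E(B,V)$ has its whole forward orbit in $Z$. The boundary map of $F$ preserves $m$ and is ergodic \cite{pommerenke81}, and $m(E(B,V)) > 0$. Hence $m(Z) = 1$.
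\end{proof}

\section{Construction of the Repeller}
\label{sec:repeller}

We use the following consequence of Bowen's formula \cite{PU}. Let $G_1, \dots, G_\ell$ be contractions of a closed disk $\overline B$ into its interior, univalent near $\overline B$, with pairwise disjoint images. If $\sum_j \min_{\overline B} |G_j'| > 1$, then their limit set has Hausdorff dimension greater than $1$.

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
Let $c_1, c_2$ be the constants of Theorem \ref{thm:fluctuations}. We first fix some auxiliary data, and then let a parameter $L$ tend to infinity. Implicit constants will not depend on $L$.

\medskip

{\em Step 1.} Choose $r_0$ from Theorem \ref{thm:linear} with $\varepsilon = c_2/8$. Cover the compact set $\varphi(\{|z| \le r_0\})$ by finitely many disks
$$
B(x_i, d(x_i)/10), \qquad x_i \in U, \quad 1 \le i \le N .
$$
Let $B_i = B(x_i, 2d(x_i))$, and let $V_i$ be the component of $U \cap B_i$ that contains $x_i$. Apply Lemma \ref{lem:links} to each chart $(B_i,V_i)$ with $\varepsilon = c_2/(4N)$. We obtain finitely many links in all, common values of $\sigma$ and $r_1$, and an exceptional set $Y$ with $m(Y) \le c_2/4$.

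Let $\mathcal S_L$ be the set of $r_0$-good points $z = r\zeta$ such that
$$
L/2 \le t(z) \le L, \qquad \zeta \notin Y, \qquad \log|\varphi'(z)| \ge c_1\sqrt{L/2}.
$$
For large $L$, its $dt\,dm$ measure is at least
$$
\frac{3c_2}{4} \cdot \frac L2 - \frac{c_2 L}{8} = \frac{c_2 L}{4}.
$$
To each $z \in \mathcal S_L$ we attach three labels:
\begin{itemize}
\item the time $n = n(z)$;
\item the first index $i$ such that $f^n(\varphi(z)) \in B(x_i, d(x_i)/10)$;
\item the first of the chosen links $H : (B',V') \to (B_i,V_i)$ whose chart satisfies the conclusion of Lemma \ref{lem:links} at $\zeta$.
\end{itemize}
By \eqref{eq:time}, there are $O(L)$ possible triples of labels. Hence they are constant on a measurable subset $\mathcal S \subset \mathcal S_L$ with
\begin{equation}
\label{eq:mass}
\int_{\mathcal S} \frac{dA(z)}{1-|z|} \gtrsim 1 .
\end{equation}
From now on, $n$, $i$ and $H$ are the labels of $\mathcal S$.

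\medskip

{\em Step 2.} Let $z \in \mathcal S$ and $w = \varphi(z)$. Since $f^n(w)$ is within $d(x_i)/10$ of $x_i$, it lies in $V_i$, and
$$
B(x_i, 3d(x_i)) \subset B\bigl( f^n(w), 4d(f^n(w)) \bigr).
$$
By Lemma \ref{lem:good}, there is a branch $\Phi_z$ of $f^{-n}$ on $B(x_i, 3d(x_i))$ that takes $f^n(w)$ to $w$ and satisfies
\begin{equation}
\label{eq:branch}
\Phi_z(\overline{B_i}) \subset B(w, 8d(w)), \qquad |\Phi_z'| \asymp d(w) \quad \text{on } \overline{B_i}.
\end{equation}
The point $w$ lies in one of finitely many bounded disks $B'$, and it leaves every compact subset of $U$ as $L \to \infty$. Hence $d(w) \to 0$ uniformly.

For large $L$, we thus have $8d(w) < \sigma$, and so $\Phi_z(\overline{B_i}) \subset B'$. The set $\Phi_z(V_i)$ is a connected subset of $f^{-n}(U) \cap B'$ that contains $w \in V'$. It is therefore contained in $V'$. It follows that $G_z = H \circ \Phi_z$ satisfies
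\begin{equation}
\label{eq:G}
G_z(\overline{B_i}) \subset B_i, \qquad G_z(V_i) \subset V_i, \qquad |G_z'| \asymp |\Phi_z'|, \qquad |G_z'| \le \tfrac12
\end{equation}
on $\overline{B_i}$. All the maps $G_z$ are inverse branches of the same iterate $f^q$. Two of them either coincide or have disjoint images of $\overline{B_i}$, and they coincide only if the corresponding branches $\Phi_z$ do.

\medskip

{\em Step 3.} We now count the distinct branches. Changing variables in \eqref{eq:mass} and using \eqref{eq:koebe}, we get
$$
1 \, \lesssim \, \int_{\varphi(\mathcal S)} \frac{dA(w)}{(1-|z|)\,|\varphi'(z)|^2} \, \lesssim \, e^{-c_1\sqrt{L/2}} \int_{\varphi(\mathcal S)} \frac{dA(w)}{d(w)} .
$$
Fix a branch $\Phi$, and consider the points $w = \varphi(z)$ with $z \in \mathcal S$ and $\Phi_z = \Phi$. By \eqref{eq:branch}, they lie in the set $\Phi(B_i)$, whose area is $O(\min|\Phi'|^2)$, and they satisfy $d(w) \asymp \min|\Phi'|$. They contribute $O(\min|\Phi'|)$ to the last integral. Summing over the distinct branches, of which there are at most countably many, we find that
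$$
\sum_{G} \min_{\overline{B_i}} |G'| \, \gtrsim \, e^{c_1\sqrt{L/2}} .
$$
Fix $L$ so large that the sum exceeds $1$, and keep finitely many branches for which it still does. Their limit set $\Lambda$ has dimension greater than $1$.

\medskip

{\em Step 4.} The set $\Lambda$ is compact, $f^q(\Lambda) = \Lambda$, and $|(f^q)'| \ge 2$ on $\Lambda$. In particular, $\Lambda$ lies in the Julia set. Every point of $\Lambda$ is a limit of images of $x_i$ under compositions of the chosen branches. By \eqref{eq:G}, these images belong to $V_i \subset U$. Hence $\Lambda \subset \partial U$.
\end{proof}

\part{Appendix}
\appendix

\section{A Natural Boundary}
\label{sec:continuation}

The result below needs no growth condition. For unbounded basins, it follows from work of Baker and Weinreich \cite{BW}. The bounded case is close to Azarina's theorem on invariant analytic curves \cite{azarina}. We give a direct proof of both.

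\begin{theorem}
\label{thm:continuation}
Let $U$ be the immediate basin of an attracting fixed point of a transcendental entire function $f$. A Riemann map $\varphi : \D \to U$ does not extend holomorphically across any arc of $\partial\D$.
\end{theorem}

\begin{proof}
We may assume that $\varphi(0)$ is the fixed point. Suppose $\varphi$ extends to a bounded holomorphic function on a disk $B$ centered on the unit circle, and let $I = B \cap \partial\D$.

\medskip

{\em Step 1.} We show that $F$ is a finite Blaschke product.

Suppose first that some iterate $F^n$ fails to extend holomorphically near a point of $I$. At such a point, the cluster set of an inner function is the closed unit disk \cite[Theorem II.6.6]{garnett}. The bounded set $f^n(\varphi(B \cap \D)) = \varphi(F^n(B \cap \D))$ is then dense in $U$. Thus $U$ is bounded, $f : U \to U$ is proper, and $F$ is a finite Blaschke product.

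Otherwise, every iterate extends across $I$, and $|(F^n)'| \ge \kappa^n$ on $I$ by \eqref{eq:kappa}. For large $n$, the map $F^n$ is locally conformal on $I$ and takes $I$ onto the whole circle. Writing $F = F^{n+1} \circ (F^n)^{-1}$ locally, we see that $F$ extends across all of $\partial\D$. So again $F$ is a finite Blaschke product. Its degree $k$ is at least $2$, since $|F'(0)| < 1$.

\medskip

{\em Step 2.} We show that $\varphi$ is entire. Choose $n$ with $F^n(I) = \partial\D$. The local formula $\varphi = f^n \circ \varphi \circ (F^n)^{-1}$ extends $\varphi$ to a disk $B(0,R)$ with $R > 1$. By the Schwarz lemma and reflection, $|F(z)| > |z|$ for $|z| > 1$. Hence $F^{-1}(B(0,R')) \subset B(0,R)$ for some $R' > R$. The formula
$$
\varphi(w) = \frac1k \sum_{F(z) = w} f(\varphi(z))
$$
holds in $\D$ and extends $\varphi$ to $B(0,R')$. The radius of convergence of $\varphi$ must therefore be infinite.

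\medskip

{\em Step 3.} The identity $f \circ \varphi = \varphi \circ F$ now holds away from the poles of $F$. Since $\varphi$ is unbounded near infinity, $F$ has no finite poles, so $F(z) = e^{i\theta} z^k$. If $\varphi$ were a polynomial, then $f \circ \varphi$ and $f$ would be polynomials too. Hence $\varphi$ is transcendental, and there is a closed disk $K \subset \{|z| > 1\}$ with $\varphi(K) \subset U$.

The iterates of $f$ are uniformly bounded on $\varphi(K)$, so $\varphi$ is bounded on $\bigcup_n F^n(K)$. This union contains arbitrarily large circles centered at the origin. By the maximum principle and Liouville's theorem, $\varphi$ is constant, which is absurd.
\end{proof}

\end{document}
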